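\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A Cube-Root Lower Bound for Equilateral Sets\\ in Arbitrary Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Petty's conjecture asserts that every $n$-dimensional normed space contains $n+1$ points at equal mutual distances. Existing general constructions correct an approximate solution inside a subspace that resembles $\ell_2^m$ or $\ell_\infty^m$, and they yield $\exp(c\sqrt{\log n})$ points. This paper develops a \emph{solvability certificate} for distance equations that needs no model subspace. The certificate rests on Brouwer's fixed-point theorem, and its hypothesis is one inequality between two weighted volumes. An entropy argument shows that the inequality can be met in every normed space. It follows that every $n$-dimensional normed space contains an equilateral set of at least $n^{1/3}/(2000\log n)$ points. We also obtain isometric embeddings of all nearly equilateral metrics on $p$ points in dimension $O(p^4\log^3p)$, and large families of pairwise touching translates of any convex body.
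\end{abstract}

\section{Introduction}
A subset of a normed space $X$ is equilateral if all its nonzero distances coincide. The largest size of such a set is denoted by $e(X)$. Petty \cite{petty} proved that $e(X)\le 2^n$ in dimension $n$, and the conjecture that bears his name states that $e(X)\ge n+1$. The conjecture holds for $n\le3$ \cite{petty} and $n=4$ \cite{makeev}, and a proof for $n=5$ was given recently in \cite{yang}. Background can be found in the survey \cite{survey}.

In high dimension, the difficulty is that the distances must agree exactly. Volume and concentration estimates produce many points at nearly equal distances \cite{abv}, but an arbitrary norm offers no evident way to remove the remaining errors. Brass \cite{brass} and Dekster \cite{dekster} removed them with Brouwer's theorem inside an almost Euclidean subspace, which gives $e(X)\ge c(\log n)^{1/3}$. Swanepoel and Villa \cite{sv} did the same near $\ell_\infty^m$. Together with the dichotomy of Alon and Milman \cite{am}, this gives $e(X)\ge\exp(c\sqrt{\log n})$, the best published general bound that we know. Stronger results hold for special classes of norms \cite{kobos,frankl}.

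These general constructions cannot reach any power of $n$. For $s=\sqrt{\log n}$, the space $\ell_s^n$ contains good copies of $\ell_2^m$ or $\ell_\infty^m$ only for $m\le\exp(C\sqrt{\log n})$. A larger bound has to come from the given norm itself.

We take our approach from the power flow certificates of Nguyen, Dvijotham, Yu and Turitsyn \cite{ndyt}. They recast nonlinear equations as a fixed-point problem on a convex set and replace the search for a solution by one scalar inequality. Brouwer's theorem then certifies a whole region of right-hand sides, with no contraction or uniqueness required. We construct a certificate of this kind for distance equations. In \cite{ndyt}, nondegeneracy is measured by the inverse Jacobian at a known solution. Here we have neither a known solution nor a differentiable norm, so we measure it by the volume gained when some constraints are dropped. The outcome is
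\begin{equation}\label{eq:headline}
e(X)\ \ge\ \frac{n^{1/3}}{2000\,\log n}
\end{equation}
for every real normed space of dimension $n\ge2$.

We do not prove Petty's conjecture, and we have not optimized the constants. The bound \eqref{eq:headline} is of interest only for large $n$.

The paper proceeds as follows. Section~\ref{sec:background} sets up the distance equations and lists the results that we quote. Section~\ref{sec:cert} proves the certificate and states that its hypothesis can always be met. Section~\ref{sec:app} derives \eqref{eq:headline} and two further applications. Section~\ref{sec:toy} evaluates the certificate for the maximum norm and locates the source of the exponent $1/3$. The supporting lemmas and the entropy argument are in the Appendix.

\section{Background and notation}\label{sec:background}
Logarithms are natural. We use the following symbols:
\begin{align*}
&X=(\R^n,\norm{\cdot}),\ B:\ \text{a normed space and its closed unit ball}\\
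&p\ge3,\ N=np:\ \text{the number of points and the dimension of }X^p\\
&\cE:\ \text{the set of unordered pairs in }\{1,\dots,p\}\\
&d_e(x)=\norm{x_i-x_j}\ \text{ for } x\in X^p \text{ and } e=\{i,j\}\in\cE\\
&\One,\ \One_I\in\R^{\cE}:\ \text{the all-ones vector and the indicator vector of }I\subset\cE\\
&h(\cdot),\ h(\cdot\mid\cdot):\ \text{differential entropy and conditional entropy.}
\end{align*}
Products and inequalities of vectors are entrywise. A \emph{$k$-matching} is a set of $k$ disjoint pairs.

Given target distances $\delta\in\R^{\cE}$, we study the equations
\begin{equation}\label{eq:dist}
d_e(x)=\delta_e,\qquad e\in\cE .
\end{equation}
The equilateral case is $\delta=\One$. For $r\in(0,\infty)^{\cE}$, the relaxed system defines the convex set
\[
C(r)=\{x\in X^p:\ d_e(x)\le r_e\text{ for all }e\in\cE\}.
\]
A \emph{weight} is a bounded log-concave function $W:X^p\to[0,\infty)$ that has bounded support and positive integral and is invariant under permutations of the $p$ points. Given a weight, we write
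\[
V(r)=\int_{C(r)}W(x)\,dx .
\]
If $I$ is a matching, then $C(\One+\One_I)$ is obtained from $C(\One)$ by dropping the constraints in $I$. Indeed, the triangle inequality through a third point makes the bounds $d_e\le2$ for $e\in I$ automatic.

\begin{theorem}[Brouwer]\label{thm:brouwer}
Every continuous map from a nonempty compact convex subset of a Euclidean space into itself has a fixed point.
\end{theorem}

Besides the chain rule for entropy and the fact that conditioning does not increase it, we use four inequalities.
\begin{itemize}
\item \emph{Pr\'ekopa's theorem} \cite{prekopa}. Integrating a log-concave function over some of its variables gives a log-concave function of the others.
\item \emph{The sharp Young inequality} \cite{beckner,bl}. For nonnegative measurable $F_1,F_2,F_3$ on $\R^n$,
\begin{equation}\label{eq:young}
\iint F_1(u)F_2(v)F_3(u-v)\,du\,dv\le e^{-\kappa n}\prod_{i=1}^3\|F_i\|_{L^{3/2}},\qquad \kappa=\log\frac{2}{\sqrt3}>0.1438 .
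\end{equation}
\item \emph{The varentropy bound} of V.~H.~Nguyen and L.~Wang \cite[Theorem 2.3]{fmw}. If $Y$ has a log-concave density $f$ on $\R^n$, then $\operatorname{Var}(\log f(Y))\le n$.
\item \emph{Gibbs' inequality}, a case of Jensen's inequality. If $Y$ has finite entropy and $F\ge0$ is integrable, then
\begin{equation}\label{eq:gibbs}
h(Y)+\Ex\log F(Y)\le\log\int F .
\end{equation}
\end{itemize}

Our plan has three parts. We let the upper bounds on the distances vary over a polytope $Q$, and we attach a configuration to each point of $Q$ in a continuous way. Next, a volume inequality shows that all these configurations can be kept outside $C(\delta)$. Finally, we define a self-map of $Q$ that penalizes relaxing the longest edges. Its fixed points lead to a solution of \eqref{eq:dist} on a large subset of the points.

\section{Solvability certificates}\label{sec:cert}
We begin with a sufficient condition for solvability that applies to any norm and any weight.

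\begin{theorem}\label{thm:cert}
Let $p\ge3$, $1\le k\le p/2$ and $0<\gamma\le1$. Suppose that
\begin{equation}\label{eq:size}
n\gamma\ge p\log(3p/\gamma),
\end{equation}
and that some weight satisfies
\begin{equation}\label{eq:cert}
V(\One+\One_I)\ge e^{4N\gamma}\,V(\One)
\end{equation}
for one, and hence every, $k$-matching $I$. Then for each $\delta\in[1,1+\gamma]^{\cE}$ there are $x\in X^p$ and $S\subset\{1,\dots,p\}$ such that $|S|\ge p-2k+2$ and $d_e(x)=\delta_e$ for every pair $e\subset S$.
\end{theorem}

\begin{proof}[Proof (Theorem \ref{thm:cert})]
Put $\rho_e=d_e/\delta_e$, a seminorm on $X^p$. Let $Q\subset[0,1]^{\cE}$ be the convex hull of the vectors $\One_I$, where $I$ runs over the $k$-matchings. By Lemma~\ref{lem:volume} in the Appendix, $\log V$ is concave. Hence \eqref{eq:cert} gives
\begin{equation}\label{eq:gainQ}
V(\One+q)\ge e^{4N\gamma}V(\One),\qquad q\in Q.
\end{equation}

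\emph{Step 1: a continuous family of configurations.}
Let $\tau=1/\lceil1/\gamma\rceil$, so that $\gamma/2\le\tau\le\gamma$. For a grid point $a\in\{0,\tau,2\tau,\dots,1\}^{\cE}$ and $q\in[0,1]^{\cE}$, define
\[
\lambda_a(q)=\prod_{e\in\cE}\big(1-|q_e-a_e|/\tau\big)_+ .
\]
These are the multilinear interpolation weights, so $\sum_a\lambda_a(q)=1$ and $\sum_a\lambda_a(q)\,a=q$. Let $U$ be uniform on $(0,1)^N$. With the maps $T_r:(0,1)^N\to C(r)$ of Lemma~\ref{lem:coupling}, set
\[
x(q)=\sum_a\lambda_a(q)\,T_{\delta(\One+a)}(U).
\]
For each value of $U$, this is continuous in $q$. Convexity of $\rho_e$ gives
\begin{equation}\label{eq:upper}
\rho_e(x(q))\le1+q_e\le2 .
\end{equation}
In any one coordinate of $q$, the map $x(q)$ is affine between breakpoints that are $\tau$ apart, and \eqref{eq:upper} holds at the breakpoints. Changing one coordinate at a time, we get
\begin{equation}\label{eq:lip}
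|\rho_e(x(q))-\rho_e(x(q'))|\le\frac4\tau\sum_{f\in\cE}|q_f-q'_f| .
\end{equation}

\emph{Step 2: the family can be kept outside $C(\delta)$.}
Write $R(q)=\max_e\rho_e(x(q))$, and fix $q\in Q$. If $\lambda_a(q)>0$, then $\One+q\le(1+\tau)(\One+a)$. Lemma~\ref{lem:volume} and \eqref{eq:gainQ} therefore give
\[
V(\delta(\One+a))\ge V(\One+a)\ge e^{-N\tau}V(\One+q)\ge e^{3N\gamma}V(\One).
\]
If $R(q)\le1+\gamma$, then $x(q)\in C((1+\gamma)^2\One)$. Moreover, $V((1+\gamma)^2\One)\le e^{2N\gamma}V(\One)$ by Lemma~\ref{lem:volume}. It now follows from Lemma~\ref{lem:coupling} that
\begin{equation}\label{eq:prob}
\Prob\{R(q)\le1+\gamma\}\le e^{-N\gamma}.
\end{equation}

Divide $[0,1]^{\cE}$ into cubes of side $1/L$, where
\[
L=\Big\lceil\frac{4|\cE|}{\tau\gamma}\Big\rceil\le\frac{9|\cE|}{\gamma^2}\le\Big(\frac{3p}{\gamma}\Big)^2 .
\]
Select one point of $Q$ in every cube that meets $Q$. Since $2|\cE|<p^2$, condition \eqref{eq:size} shows that the number of selected points is less than $(3p/\gamma)^{p^2}\le e^{N\gamma}$. By \eqref{eq:prob} and the union bound, there is a value of $U$ for which $R>1+\gamma$ at all selected points. Fix this value. By \eqref{eq:lip}, $R$ varies by at most $4|\cE|/(\tau L)\le\gamma$ on each cube. Thus
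\begin{equation}\label{eq:outside}
R(q)>1\qquad\text{for all }q\in Q .
\end{equation}

\emph{Step 3: the self-map.}
Let $\Pi_Q$ be the Euclidean nearest-point projection onto $Q$. For $\varepsilon>0$, define
\[
\psi_e(q)=\big(\rho_e(x(q))-R(q)+\varepsilon\big)_+,\qquad \Phi(q)=\Pi_Q\big(q-\psi(q)\big).
\]
The map $\Phi:Q\to Q$ is continuous, so Theorem~\ref{thm:brouwer} provides a fixed point $q$. As in \cite{hs}, the characterization of the projection turns $\Phi(q)=q$ into
\begin{equation}\label{eq:vi}
\langle\psi(q),q'\rangle\ge\langle\psi(q),q\rangle\qquad\text{for all }q'\in Q.
\end{equation}
Choose $f\in\cE$ with $\rho_f(x(q))=R(q)$. Then $\psi_f(q)=\varepsilon$, and $q_f\ge R(q)-1>0$ by \eqref{eq:upper} and \eqref{eq:outside}. The right side of \eqref{eq:vi} is therefore positive. Taking $q'=\One_I$, we find that
\[
\max_{e\in I}\rho_e(x(q))>R(q)-\varepsilon\qquad\text{for every $k$-matching }I.
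\]

Let $\varepsilon\to0$ along a sequence for which the fixed points converge to some $q_\star\in Q$, and put $x=x(q_\star)/R(q_\star)$. Then $d_e(x)\le\delta_e$ for all $e$, and every $k$-matching contains a pair with equality. A maximal matching among the pairs with strict inequality thus has at most $k-1$ pairs. Let $S$ consist of the indices that it does not cover. Then $|S|\ge p-2k+2$, and by maximality equality holds for every pair in $S$.
\end{proof}

Condition \eqref{eq:cert} says that the constraints in a matching are far from being implied by the remaining ones. The parameter $k$ offers a trade-off. For $k=1$ the whole system \eqref{eq:dist} is solved. A larger $k$ sacrifices some points, but it increases the available volume gain in proportion to $k$, while the number of equations is unchanged.

The weight is at our disposal, and this freedom makes the certificate applicable to every norm.

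\begin{theorem}\label{thm:weight}
Let $p\ge3$, $1\le k\le p/2$ and $M=6\lceil400\,p\log p\rceil$. If $n\ge3000M^2$, then there is a weight on $X^p$ such that, for every $k$-matching $I$,
\[
V(\One+\One_I)\ge\exp\Big(\frac{kn}{5M^2}\Big)V(\One).
\]
\end{theorem}

Theorem~\ref{thm:weight} is proved in Appendix~\ref{app:weight}. The weight comes from a uniformly random configuration of $M$ points with diameter at most one, in which some points are frozen. Translation invariance forces each further point to reveal information about the position of the rest. We convert this information into a volume gain.

For later use we record that, for $p\ge3$,
\begin{equation}\label{eq:M}
2400\,p\le M\le2402\,p\log p,\qquad 8.8\le\log M\le8.2\log p .
\end{equation}
The last inequality follows from $M\le884p^2$ and $884\le3^{6.2}$. Combining the two theorems gives a solvability region that does not depend on the norm.

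\begin{corollary}\label{cor:region}
Let $p\ge3$ and $1\le k\le p/2$, and suppose that
\begin{equation}\label{eq:region}
n\ge\frac{4\cdot10^9\,p^4\log^3p}{k},\qquad 1\le\delta_e\le1+\frac{k}{2\cdot10^8\,p^3\log^2p}\quad(e\in\cE).
\end{equation}
Then in every $n$-dimensional normed space, the equations \eqref{eq:dist} have a solution on some subset of at least $p-2k+2$ indices.
\end{corollary}

\begin{proof}
By \eqref{eq:M} and \eqref{eq:region},
\[
n\ge\frac{80\,p^2M^2\log M}{k}\ge160\,pM^2\log M\ge3000M^2 .
\]
Put $\gamma=k/(20pM^2)$. Then $4N\gamma=kn/(5M^2)$, so Theorem~\ref{thm:weight} gives \eqref{eq:cert}. Since $3p/\gamma\le60p^2M^2\le M^4$, we also have $n\gamma\ge4p\log M\ge p\log(3p/\gamma)$, which is \eqref{eq:size}. Finally, \eqref{eq:M} shows that $\delta\in[1,1+\gamma]^{\cE}$. Theorem~\ref{thm:cert} applies.
\end{proof}

\section{Applications}\label{sec:app}
We apply Corollary~\ref{cor:region} to three problems. Taking $k$ proportional to $p$ gives the largest equilateral sets, while $k=1$ preserves a prescribed metric in full.

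\subsection{Equilateral sets}
\textbf{Equilateral set problem:} Given only the dimension of $X$, find as many points as possible at mutual distance one.

\begin{theorem}\label{thm:main}
Every real normed space $X$ of dimension $n\ge2$ satisfies $e(X)\ge n^{1/3}/(2000\log n)$.
\end{theorem}

\begin{proof}
Let $m=\lfloor n^{1/3}/(2000\log n)\rfloor$. We find $m+1$ equilateral points. This is trivial for $m\le1$, so assume $m\ge2$, and take $p=2m$ and $k=\lceil m/2\rceil$. Then $p\le n^{1/3}$, and
\[
\frac{4\cdot10^9\,p^4\log^3p}{k}\le1.28\cdot10^{11}\,m^3\Big(\frac{\log n}{3}\Big)^3\le\frac{1.28\cdot10^{11}}{27\cdot8\cdot10^9}\,n<n .
\]
Corollary~\ref{cor:region} with $\delta=\One$ gives $p-2k+2\ge m+1$ points at mutual distance one.
\end{proof}

\subsection{Isometric embeddings}
\textbf{Embedding problem:} Find a set of metrics on $p$ points, with nonempty interior, all of which embed isometrically in every normed space of a given dimension.

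The case $k=1$ of Corollary~\ref{cor:region} provides such a set. Let $p\ge3$ and $n\ge4\cdot10^9p^4\log^3p$. If the largest and smallest distances of a metric on $p$ points have ratio at most $1+(2\cdot10^8p^3\log^2p)^{-1}$, then, after scaling, the metric satisfies \eqref{eq:region}. It therefore embeds isometrically in every $n$-dimensional normed space.

\subsection{Pairwise touching translates}
\textbf{Touching problem:} Given a convex body $K\subset\R^n$, find many translates of $K$ that meet pairwise and have disjoint interiors.

Two translates $K+u$ and $K+v$ touch exactly when $u-v$ lies on the boundary of $K-K$. We apply Theorem~\ref{thm:main} to the norm with unit ball $K-K$. It shows that every convex body in $\R^n$, $n\ge2$, symmetric or not, has at least $n^{1/3}/(2000\log n)$ pairwise touching translates.

\section{A worked example}\label{sec:toy}
For $X=\ell_\infty^n$ the volume gain can be computed exactly. Let $W$ be the indicator of $[-A,A]^N$. The integrals factor over the $n$ coordinates, and as $A\to\infty$ their ratio tends to the ratio of the volumes with one point pinned.

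Consider one coordinate. The configurations of $p$ points with diameter at most one have pinned volume $p$. Now drop the constraints in a $k$-matching $I$. If a pair in $I$ is at distance $s\in(1,2]$, then the other points range freely over an interval of length $2-s$. No second pair can then be at distance greater than one. Each pair of $I$ thus adds the volume $2\int_1^2(2-s)^{p-2}\,ds=2/(p-1)$, and
\[
\lim_{A\to\infty}\frac{V(\One+\One_I)}{V(\One)}=\Big(1+\frac{2k}{p(p-1)}\Big)^n .
\]

The logarithmic gain is of order $kn/p^2$. Theorem~\ref{thm:weight} attains this order for every norm, up to a factor of order $\log^2p$. On the other hand, \eqref{eq:size} and \eqref{eq:cert} require a logarithmic gain of at least $4p^2$, because the family in Theorem~\ref{thm:cert} has one parameter for each equation. Since $k\le p/2$, this weight can only certify $p=O(n^{1/3})$. The limitation belongs to the certificate and not to the space, as $e(\ell_\infty^n)=2^n$.

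\section{Conclusions and future work}
We have given a fixed-point certificate for distance equations in which a volume ratio takes the place of the inverse Jacobian. The certificate can be met in every normed space, and it yields equilateral sets of order $n^{1/3}/\log n$ together with an explicit box of isometrically embeddable metrics.

The gap between this bound and the conjectured value $n+1$ remains open. The example suggests two ways to narrow it. One is to find weights with a larger volume gain. The other is to replace the union bound in Step 2 by an argument that uses the fact that each distance involves only two points.

\section{Appendix}
\subsection{Properties of the weighted volume}
\begin{lemma}\label{lem:volume}
For any weight, $V$ is positive, finite, nondecreasing and log-concave on $(0,\infty)^{\cE}$. Moreover, $V(sr)\le s^NV(r)$ for $s\ge1$.
\end{lemma}

\begin{proof}
Finiteness and monotonicity are clear. Log-concavity follows from Pr\'ekopa's theorem, since the set $\{(x,r):x\in C(r)\}$ is convex.

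Call a point $(z,\dots,z)\in X^p$ diagonal. Averaging $x$ over all permutations gives a diagonal point at which $W$ is at least $W(x)$. The interior of $\{W>0\}$ is nonempty, convex and permutation invariant, so it contains a diagonal point. A neighborhood of that point lies in $C(r)$, whence $V(r)>0$.

Given $\varepsilon>0$, choose a diagonal point $o$ with $W(o)\ge(1-\varepsilon)\sup W$. The map $x\mapsto o+(x-o)/s$ takes $C(sr)$ onto $C(r)$, and
\[
W\big(o+(x-o)/s\big)\ge W(x)^{1/s}W(o)^{1-1/s}\ge(1-\varepsilon)W(x).
\]
Hence $V(r)\ge(1-\varepsilon)s^{-N}V(sr)$. Let $\varepsilon\to0$.
\end{proof}

\subsection{A simultaneous coupling}
The next lemma is Knothe's triangular construction \cite{knothe}, used as in the transport proofs of the Brunn--Minkowski and Pr\'ekopa--Leindler inequalities (compare \cite{mccann}).

\begin{lemma}\label{lem:coupling}
Fix a weight, and let $U$ be uniform on $(0,1)^N$. There are Borel maps $T_r:(0,1)^N\to C(r)$, one for each $r\in(0,\infty)^{\cE}$, with the following property. For any finitely many vectors $r_a$, any $\lambda_a\ge0$ with sum one, and any Borel set $A\subset X^p$,
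\[
\Prob\Big\{\sum_a\lambda_aT_{r_a}(U)\in A\Big\}\le\frac{\int_AW}{\prod_aV(r_a)^{\lambda_a}} .
\]
\end{lemma}

\begin{proof}
Identify $X^p$ with $\R^N$. Let $\Omega$ be the interior of $C(r)\cap\{W>0\}$, and let $f$ be the density equal to $W/V(r)$ on $\Omega$ and zero elsewhere. Let $f_i$ be its marginal on the first $i$ coordinates, with $f_0=1$. Each $f_i$ is log-concave and is positive exactly on the corresponding projection of $\Omega$. This projection is open and convex, so $f_i$ is continuous on it.

Define $z=T_r(u)$ recursively, taking $z_i$ to be the $u_i$-quantile of the density
\[
s\mapsto f_i(z_1,\dots,z_{i-1},s)/f_{i-1}(z_1,\dots,z_{i-1}).
\]
Then $z\in\Omega$, and $z_i$ depends only on $u_1,\dots,u_i$. It is continuously differentiable in $u_i$, with derivative $f_{i-1}/f_i>0$. The product of these derivatives telescopes:
\[
\prod_{i=1}^N\partial_i(T_r)_i(u)=\frac{V(r)}{W(T_r(u))}.
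\]

Put $T=\sum_a\lambda_aT_{r_a}$ and $D=\prod_i\partial_iT_i$. The arithmetic--geometric mean inequality, applied to each factor of $D$, and the log-concavity of $W$ give
\[
W(T(u))\,D(u)\ge\prod_aW(T_{r_a}(u))^{\lambda_a}\prod_a\Big(\frac{V(r_a)}{W(T_{r_a}(u))}\Big)^{\lambda_a}=\prod_aV(r_a)^{\lambda_a}.
\]
The map $T$ is triangular, and $T_i$ is strictly increasing in $u_i$. One-dimensional substitutions in the order $u_N,\dots,u_1$ show that $\int F(T(u))D(u)\,du\le\int F$ for every Borel $F\ge0$. Taking $F$ equal to $W$ on $A$ and zero elsewhere proves the lemma.
\end{proof}

\subsection{Entropy of a random configuration}\label{app:entropy}
Let $p\ge3$, $b=\lceil400p\log p\rceil$ and $M=6b$. Let $(Y_1,\dots,Y_M)$ be uniform on the convex body
\[
P=\{y\in X^M:\ y_1=0,\ \norm{y_i-y_j}\le1\text{ for all }i,j\}
\]
of dimension $(M-1)n$. Every entropy below is finite, because surjective linear images of this vector have bounded densities with bounded support. Set
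\[
H_j=h(Y_2,\dots,Y_j),\quad H_1=0,\qquad h_j=H_j-H_{j-1}=h(Y_j\mid Y_1,\dots,Y_{j-1}).
\]
Permuting the points and then translating the first one to the origin is a linear bijection of $P$, so it preserves the uniform law. Consequently, the positions of any $j-1$ points relative to another point have entropy $H_j$. By the same symmetry,
\[
h_{j+1}\le h(Y_{j+1}\mid Y_1,\dots,Y_{j-1})=h_j .
\]

\begin{lemma}\label{lem:drop}
We have $h_2-h_M\le n\log M$ and $h_{b+1}-h_{3b}\ge\kappa n/b$.
\end{lemma}

\begin{proof}
Since $Y_2\in B$, we have $h_2\le\log\vol B$. The centroid of $Y_1,\dots,Y_{M-1}$ is within $1-1/(M-1)$ of each of these points. Given them, $Y_M$ is thus uniform on a set that contains a ball of radius $1/(M-1)$. Hence $h_M\ge\log\vol B-n\log M$, which proves the first claim.

For the second claim we use the entropy form of Young's inequality (see \cite{cce}). Let $(\xi,\eta)$ have a bounded density with bounded support in $\R^n\times\R^n$. In \eqref{eq:young}, take $F_1,F_2,F_3$ to be the densities of $\xi$, $\eta$ and $\xi-\eta$, each raised to the power $2/3$. Their $L^{3/2}$ norms equal one, so \eqref{eq:gibbs} gives
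\begin{equation}\label{eq:entyoung}
h(\xi,\eta)\le\tfrac23\big(h(\xi)+h(\eta)+h(\xi-\eta)\big)-\kappa n .
\end{equation}

Split the first $3b$ points into three consecutive groups of size $b$. Let $\Sigma_i$ list the positions in group $i$ relative to the first point of that group, and put $\Sigma=(\Sigma_1,\Sigma_2,\Sigma_3)$. Let $\xi=Y_{b+1}-Y_1$ and $\eta=Y_{2b+1}-Y_1$. The passage from $(Y_2,\dots,Y_{3b})$ to $(\Sigma,\xi,\eta)$ is linear with determinant $\pm1$, so
\[
H_{3b}=h(\Sigma)+h(\xi,\eta\mid\Sigma).
\]
In the same way,
\[
h(\xi\mid\Sigma)\le h(\xi\mid\Sigma_1,\Sigma_2)=H_{2b}-h(\Sigma_1,\Sigma_2).
\]
By symmetry among the groups, this bound also holds for $\eta$ and for $\xi-\eta$. Applying \eqref{eq:entyoung} conditionally on $\Sigma$ and averaging, we obtain
\[
H_{3b}\le2H_{2b}+h(\Sigma)-2h(\Sigma_1,\Sigma_2)-\kappa n .
\]
Next, $h(\Sigma_3\mid\Sigma_1,\Sigma_2)\le h(\Sigma_3\mid\Sigma_1)=h(\Sigma_2\mid\Sigma_1)$. This says that $h(\Sigma)-2h(\Sigma_1,\Sigma_2)\le-h(\Sigma_1)=-H_b$. Since $h_j$ is nonincreasing, we conclude that
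\[
\kappa n\le(H_{2b}-H_b)-(H_{3b}-H_{2b})\le b\,(h_{b+1}-h_{3b}).\qedhere
\]
\end{proof}

We now select a window in which the conditional entropy is nearly constant. Similar pigeonhole arguments on conditional entropies are used in correlation rounding \cite{rt}.

\begin{lemma}\label{lem:window}
There is an integer $t$ with $1\le t\le b-2p$ such that $\Delta=h_{t+1}-h_{3b}$ satisfies
\[
\Delta\ge0.86\,n/M,\qquad h_{t+1}-h_{t+2p+1}\le\Delta/10 .
\]
\end{lemma}

\begin{proof}
The numbers $\Delta_t=h_{t+1}-h_{3b}$, $1\le t\le b$, are nonincreasing. By Lemma~\ref{lem:drop},
\[
\Delta_1\le n\log M,\qquad\Delta_b\ge6\kappa n/M\ge0.86\,n/M .
\]
Let $s=\lceil20\log M\rceil$. Then $0.9^s\le M^{-2}$, and $1+2ps\le b$ by \eqref{eq:M}. Suppose that $\Delta_{t+2p}<0.9\,\Delta_t$ for all $t=1+2pi$ with $0\le i<s$. Then $\Delta_b<M^{-2}n\log M<0.86\,n/M$, a contradiction. Hence one of these $t$ has $\Delta_{t+2p}\ge0.9\,\Delta_t$, and it has both required properties.
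\end{proof}

\subsection{Proof of Theorem \ref{thm:weight}}\label{app:weight}
We keep the notation of Appendix~\ref{app:entropy}. Fix $t$ and $\Delta$ as in Lemma~\ref{lem:window}, and put $J=M-t$, so that $J>2p$.

\emph{Step 1: a weight for one point.}
Condition on $(Y_1,\dots,Y_t)=y$. The remaining $J$ points are uniform on the set $P_y$ of $J$-tuples that have diameter at most one and lie in $K_y=\bigcap_{i\le t}(y_i+B)\subset B$. For almost every $y$, the set $P_y$ is a convex body, and these $J$ points share a marginal density $f_y$. This density is log-concave and vanishes outside $K_y$. Let $\theta_y$ be its entropy, and define
\[
w_y=\min\{f_y,\ e^{-\theta_y}\}.
\]
Then $w_y$ is bounded and log-concave, and $\int w_y\le1$. Averaging over $y$,
\begin{equation}\label{eq:means}
\Ex\,\theta_y=h_{t+1},\qquad\Ex\log\vol P_y=\sum_{j=t+1}^Mh_j .
\end{equation}
We have $\log w_y=\log f_y-(\log f_y+\theta_y)_+$. Under $f_y$, the variable $\log f_y+\theta_y$ has mean zero and variance at most $n$, by the varentropy bound. The mean of its positive part is half the mean of its absolute value. Therefore
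\begin{equation}\label{eq:logw}
\int f_y\log w_y\ge-\theta_y-\tfrac12\sqrt n .
\end{equation}

For $0\le2i\le j\le J$, let $Z_y(j,i)$ be the integral of $w_y(x_1)\cdots w_y(x_j)$ over the $j$-tuples in which all pairs outside a fixed $i$-matching are at distance at most one. It does not depend on the choice of the matching. Define
\[
c(j,i)=-\Ex\log Z_y(j,i).
\]
Since $Z_y(j,i)\le1$ and $Z_y(j,i)$ is nondecreasing in $i$, the numbers $c(j,i)$ are nonnegative and nonincreasing in $i$.

\emph{Step 2: small configurations are cheap and large ones are expensive.}
Apply \eqref{eq:gibbs} to the conditional law of $(Y_{t+1},\dots,Y_{t+j})$, with $F$ the integrand of $Z_y(j,0)$. Using \eqref{eq:logw} and \eqref{eq:means}, we get
\[
c(j,0)\le\sum_{l=1}^j(h_{t+1}-h_{t+l})+\tfrac12j\sqrt n .
\]
In particular, all $c(j,i)$ are finite. From $n\ge3000M^2$ and $\Delta\ge0.86\,n/M$ it follows that $\sqrt n\le\Delta/45$. Lemma~\ref{lem:window} then gives
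\begin{equation}\label{eq:cheap}
c(2p,0)\le2p\Big(\frac{\Delta}{10}+\frac{\Delta}{90}\Big)=\frac{2p\Delta}{9}.
\end{equation}
On the other hand, $w_y\le e^{-\theta_y}$ and $w_y$ vanishes outside $K_y$, so $Z_y(J,0)\le e^{-J\theta_y}\vol P_y$. By \eqref{eq:means},
\begin{equation}\label{eq:expensive}
c(J,0)\ge\sum_{j=t+1}^M(h_{t+1}-h_j)\ge\frac{M\Delta}{2}.
\end{equation}
Here every term of the sum is nonnegative, and the terms with $j\ge3b=M/2$ are at least $\Delta$.

\emph{Step 3: second differences give volume gains.}
Let $2i+2\le j$. Denote by $\mu$ the measure on $(j-2)$-tuples whose total mass is $Z_y(j-2,i)$. For such a tuple, let $\varphi$ be the integral of $w_y$ over the points within distance one of all its members. Then
\[
Z_y(j-1,i)=\int\varphi\,d\mu,\qquad Z_y(j,i+1)=\int\varphi^2\,d\mu .
\]
The Cauchy--Schwarz inequality gives $Z_y(j,i+1)\,Z_y(j-2,i)\ge Z_y(j-1,i)^2$. Hence
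\[
c(j,i)-c(j,i+1)\ge c(j,i)-2c(j-1,i)+c(j-2,i).
\]
Define
\[
g(j)=c(j,0)-c(j,k),\qquad \Gamma(j)=\sum_{i=0}^{k-1}c(j,i),\qquad \sigma(j)=\Gamma(j)-\Gamma(j-1).
\]
Summing the last inequality over $0\le i<k$, and recalling that $2k\le p$, we obtain
\begin{equation}\label{eq:second}
g(j)\ge\sigma(j)-\sigma(j-1),\qquad p\le j\le J.
\end{equation}

Put $G=kn/(5M^2)$. We claim that $g(j)\ge G$ for some $j$ with $p\le j\le J$. Suppose not. We have $\Gamma(p)\ge0$, and $\Gamma(2p)\le2pk\Delta/9$ by \eqref{eq:cheap}. So there is a $j_0$ with $p<j_0\le2p$ and $\sigma(j_0)\le2k\Delta/9$. By \eqref{eq:second}, $\sigma(j)\le2k\Delta/9+MG$ for $2p<j\le J$. Consequently,
\[
\Gamma(J)\le\frac{2pk\Delta}{9}+(J-2p)\Big(\frac{2k\Delta}{9}+MG\Big)\le\frac{2kM\Delta}{9}+M^2G .
\]
Also $c(J,i)\ge c(J,k)>c(J,0)-G$ for $i<k$, so \eqref{eq:expensive} gives
\[
\Gamma(J)\ge k\Big(\frac{M\Delta}{2}-G\Big).
\]
Comparing the two bounds yields $\frac5{18}kM\Delta\le(M^2+k)G\le\frac{10}{9}M^2G$. Thus
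\[
G\ge\frac{k\Delta}{4M}\ge0.215\,\frac{kn}{M^2},
\]
contrary to the definition of $G$. The claim follows.

\emph{Step 4: the weight for $p$ points.}
Fix $j$ with $p\le j\le J$ and $g(j)\ge G$. Since $g(j)$ is an average over $y$, we can choose $y$ with $Z_y(j,0)>0$ and
\[
Z_y(j,k)\ge e^GZ_y(j,0).
\]
Let $\chi(x_1,\dots,x_j)$ be the indicator that $\norm{x_l-x_{l'}}\le1$ for every pair $\{l,l'\}$ not contained in $\{1,\dots,p\}$. Define
\[
W(x_1,\dots,x_p)=\int\chi(x_1,\dots,x_j)\prod_{l=1}^jw_y(x_l)\,dx_{p+1}\cdots dx_j ,
\]
with no integration if $j=p$. This function is bounded, permutation invariant and supported in $B^p$. It is log-concave by Pr\'ekopa's theorem. Finally, $V(\One)=Z_y(j,0)>0$, and $V(\One+\One_I)=Z_y(j,k)$ for every $k$-matching $I\subset\cE$. So $W$ is a weight with the required gain. \hfill$\square$

\end{document}
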